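\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pf}{\noindent{\bf Proof}\ \ }
\newcommand{\head}[1]{\medskip\noindent{\bf #1}.}
\begin{document}
\title{The growth of finite groups of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the enumeration theorems of Higman, Sims and Pyber to groups of given rank. The number of groups of order $p^n$ and rank at most $r$ is $p^{r^3\psi(n/r)+O(nr^{5/3}\log r)}$, uniformly in $p$, $n$ and $r$, where $\psi$ is an explicit piecewise polynomial function. The corresponding formula holds for every order. In particular there are at most $N^{(1/4+o(1))r^2}$ groups of order $N$ and rank at most $r$ as $r\to\infty$, and the constant $1/4$ is best possible. When $n\geq 4r$ the full growth is already attained by powerfully nilpotent groups. We also determine, for odd $p$, the growth of all powerfully nilpotent groups of order $p^n$, with no restriction on the rank or the exponent.
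\end{abstract}

\section{Introduction and basic properties}

In this paper we count the finite groups of given order and given rank. The {\it rank} of a finite group is the least $r$ such that each of its subgroups can be generated by $r$ elements. We write $f_r(N)$ for the number of isomorphism classes of groups of order $N$ and rank at most $r$.

Higman \cite{hi} and Sims \cite{si} showed that there are $p^{\frac{2}{27}n^3+O(n^{8/3})}$ groups of order $p^n$, and Pyber \cite{py} extended the upper bound to all orders. Much finer estimates have recently been obtained by Li and Qiao \cite{lq} and by Su and Xia \cite{sx}. The groups responsible for this growth need about $2n/3$ generators, and these theorems say little when the rank is small compared with $n$. That is the range governed by powerful $p$-groups, and there the available bounds come from counting presentations. The work of Lubotzky and Mann \cite{lm,ma} gives $f_r(p^n)\leq p^{O(nr^2\log r)}$. Traustason and Williams determined the growth of powerfully nilpotent groups of exponent $p^2$, where all their presentations are consistent \cite{tw}, and enumerated those of rank $2$ \cite{tw2}. For rank $r$ their presentations give the bound $p^{nr^2/2+O(nr)}$, and the difficulty is to decide how many of them are consistent. We know of no earlier determination of the leading term, even for powerful groups.

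We will show that
$$f_r(p^n)=p^{r^3\psi(n/r)+O(nr^{5/3}\log r)}$$
for the function $\psi$ defined below, and that $f_r(N)$ is essentially the product of these numbers over the prime powers in $N$ (Theorems 4.5 and 5.2). The main term is the familiar $\frac{2}{27}n^3$ when $n\leq 3r/2$, and it is asymptotic to $nr^2/4$ when $n/r$ is large. Our error term does not compete with \cite{lq,sx} when the rank is unrestricted. The point is that it remains of smaller order than the main term however large $n$ is.

We borrow from Sims the idea of looking for a subgroup with few generators that has the same derived subgroup as $G$. There need not be one, but we will see that there always is after passing to a subgroup of small index. We then use powerful groups to show that the cost of each step back up to $G$ is independent of the order. In the last section we remove the restriction on the exponent from the growth theorem of \cite{tw}. Only Section 5 uses the classification of finite simple groups.

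Throughout, $r\geq 2$, all implied constants are absolute, and $\log$ is to base $2$. For a finite $p$-group $G$ we put $\ell(G)=\log_p|G|$, and $d(G)$ is the minimal number of generators.

\head{Definition} Let $\psi:[0,\infty)\to[0,\infty)$ be given by
$$\psi(t)=\begin{cases}2t^3/27&\text{if }0\leq t\leq 3/2,\\ (t-1)/2&\text{if }3/2\leq t\leq 2,\end{cases}
\qquad \psi(t+2)=\psi(t)+\tfrac12 .$$
This function is continuous and increasing, and it is convex on $[0,2]$. Hence $t/4-1/2\leq\psi(t)\leq t/4$.

\begin{lemm}
If $0\leq x_i,b_i\leq r$ and $\sum_i(x_i+b_i)\leq n$, then $\frac12\sum_i x_i^2b_i\leq r^3\psi(n/r)$.
\end{lemm}
\pf By scaling we may take $r=1$. On $[0,t]$ the function $x^2(t-x)$ increases up to $x=2t/3$ and then decreases. Thus $\frac12x^2b\leq\psi(x+b)$ for $0\leq x,b\leq 1$. It remains to see that $\psi(u)+\psi(v)\leq\psi(u+v)$, and here we may assume $u,v\in[0,2]$. By convexity the left side is at most $\psi(0)+\psi(u+v)$ if $u+v\leq2$, and at most $\psi(2)+\psi(u+v-2)=\psi(u+v)$ otherwise. $\Box$

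\head{Powerful groups} A $p$-group $U$ is {\it powerful} if $U'\leq U^p$ for odd $p$, or $U'\leq U^4$ for $p=2$. Following \cite{tw}, it is {\it powerfully nilpotent} if it also has a chain $U=H_0\geq\cdots\geq H_c=\{1\}$ with $[H_{i-1},U]\leq H_i^p$. This is the case whenever $U'\leq U^{p^2}$ \cite[Section 1]{tw}. We need the following facts. For the first two see \cite{lm} or \cite[Chapters 2 and 3]{ddms}, and for the third see \cite{fa}.
\begin{itemize}
\item[(P1)] Let $U=\langle u_1,\ldots,u_d\rangle$ be powerful and put $U_j=U^{p^j}$. Then $U=\langle u_1\rangle\cdots\langle u_d\rangle$ and $U$ has rank at most $d$. The group $U_j$ is powerful and is generated by the $u_k^{p^j}$. We have $U_{j+1}=\{x^p:x\in U_j\}$ and $[U_i,U_j]\leq U_{i+j+1}$. The bound on the rank also holds for powerful pro-$p$ groups.
\item[(P2)] A finite $p$-group of rank at most $r$ has a powerful characteristic subgroup of index at most $p^{r(\lceil\log r\rceil+1)}$.
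\item[(P3)] Let $U$ be powerful. Then $o([x,y])\leq o(x)$ for $x,y\in U$. If $K=U^p$, or if $p$ is odd and $K=U$, then $\{x\in K:x^{p^e}=1\}$ is a subgroup of order $|K:K^{p^e}|$.
\end{itemize}
We also use the standard fact \cite[IV.6]{br} that there are at most $|H^2(X,Z(H))|$ equivalence classes of extensions $1\to H\to G\to X\to1$ inducing a given homomorphism $X\to\Out(H)$.

\section{Subgroups of small Sims rank}

\head{Definition} The {\it Sims rank} of a finite $p$-group $G$ is the least number of generators of a subgroup $H$ with $H'=G'$.

\head{Remark} To have $H'=G'$ it suffices that $H'\gamma_3(G)=G'$ \cite[Proposition 3.8]{bnv}, and hence that $H'(G')^p\gamma_3(G)=G'$.

\medskip
We start with two lemmas on a vector space $\mathcal W$ of alternating forms on a finite $\F_p$-space $V$. We say that a form {\it vanishes on} a subspace $Y$ if it is zero on $Y\times Y$. The first lemma is a variant of a classical observation of Flanders \cite{fl}, valid over every field.

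\begin{lemm}
If every form in $\mathcal W$ has rank at most $R$, then all these forms vanish on a common subspace of codimension at most $2R$.
\end{lemm}
\pf We use induction on $R$, and may assume that some $\omega\in\mathcal W$ has rank $R>0$. Its radical $V_1$ has codimension $R$. Let $\omega'\in\mathcal W$ have rank $\delta$ on $V_1$, and choose $D\leq V_1$ of dimension $\delta$ on which $\omega'$ is non-degenerate. The orthogonal complement $D^\perp$ in $V$ is the same for $\omega'$ and for $\omega+\omega'$, and both forms have rank at most $R-\delta$ on $D^\perp$. Their difference has rank $R$ there. Hence $\delta\leq R/2$. By induction all the forms vanish on a subspace of codimension at most $R$ in $V_1$. $\Box$

\begin{lemm}
Suppose $\dim\mathcal W\leq r$ and let $\rho\geq2$ be an integer. There is a subspace $Y_0\leq V$ of dimension $O(\rho+r/\rho)$ such that every form in $\mathcal W$ that vanishes on $Y_0$ has rank less than $2\rho$.
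\end{lemm}
\pf Let $m=2\rho+\lceil2(r+2)/\rho\rceil$, so that $(\rho-1)m-\rho^2\geq r+2$. Let $Y_0$ be spanned by independent uniformly random vectors $x_1,\ldots,x_m,y_1,\ldots,y_m$, and consider a form $\omega$ of rank at least $2\rho$.

If the $x_i$ span a space of dimension less than $\rho$ modulo the radical of $\omega$, then some $\rho$ of them span the others modulo the radical. This has probability at most $2^mp^{-\rho(m-\rho)}$. Otherwise each $y_j$ is orthogonal to all the $x_i$ with probability at most $p^{-\rho}$. Thus $\omega$ vanishes on $Y_0$ with probability at most
$$p^{m-\rho(m-\rho)}+p^{-\rho m}\leq 2p^{-r-2}.$$
As $|\mathcal W|\leq p^r$, some choice of $Y_0$ works. $\Box$

\begin{theo}
Every group $G$ of order $p^n$ and rank at most $r$ has a subgroup of index at most $p^{n/r^{1/3}}$ whose Sims rank is $O(r^{2/3})$.
\end{theo}
\pf Let $\rho=\lceil r^{1/3}\rceil$ and choose $G_0\leq G$ minimising
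$$\ell(G_0')+\rho\log_p|G:G_0|.$$
Comparison with $G$ shows that $\log_p|G:G_0|\leq n/\rho$. Put $V=G_0/\Phi(G_0)$ and $W=G_0'/(G_0')^p\gamma_3(G_0)$. Commutation gives an alternating map $V\times V\to W$ whose values span $W$. The dual of $W$ is therefore a space $\mathcal W$ of alternating forms on $V$, of dimension at most $r$.

Let $Y\leq V$ have codimension $c$ and preimage $G_1$ in $G_0$. The forms vanishing on $Y$ annihilate the image of $G_1'$ in $W$. By the choice of $G_0$, they thus form a space of dimension at most
$$\ell(G_0')-\ell(G_1')\leq\rho c.$$

Now take $Y_0$ as in Lemma 2.2 and let $\mathcal W_0$ be the space of forms in $\mathcal W$ vanishing on $Y_0$. By Lemma 2.1 these all vanish on a subspace of codimension at most $4\rho$. Hence $\dim\mathcal W_0\leq4\rho^2$. As long as $\mathcal W_0\neq0$, we can decrease its dimension by adding two vectors to $Y_0$. We arrive at a subspace of dimension $O(r/\rho+\rho^2)=O(r^{2/3})$ on which no non-zero form in $\mathcal W$ vanishes. Preimages of a basis of this subspace generate a subgroup $H$ such that $H'$ maps onto $W$. By the remark above, $H'=G_0'$. $\Box$

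\section{Bounding the number of extensions in terms of the rank}

To use Theorem 2.3 we must count the groups containing a given group with index $p$. Listing the possible automorphisms gives about $p^{rn}$, which is too much when $n$ is large. In this section we obtain a bound that does not involve $n$. A bound like the one in the first lemma is due to Segal and Shalev \cite{ss}, and we include a short proof.

\begin{lemm}
If $G$ is a $p$-group of rank at most $r$, then a Sylow $p$-subgroup $S$ of $\Aut(G)$ has rank at most $4r^2$.
\end{lemm}
\pf Let $A$ be a maximal $S$-invariant abelian subgroup of $G$. It is normal, as $S$ contains the inner automorphisms. Also $C_G(A)=A$, since otherwise $S$ would fix a non-trivial element of $C_G(A)/A$ and we could enlarge $A$. For $\sigma\in C_S(A)$ and $g\in G$ we thus have $g^{-1}g^\sigma\in A$. Evaluating at generators of $G$ embeds $C_S(A)$ in a direct product of $r$ copies of $A$, so $C_S(A)$ has rank at most $r^2$.

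Let $\Lambda$ be the endomorphism ring of $A$, which has additive rank at most $r^2$, and put $\Gamma_i=1+p^i\Lambda$. For $i\geq2$ the $p$th power map takes $\Gamma_i/\Gamma_{i+1}$ onto $\Gamma_{i+1}/\Gamma_{i+2}$. Hence $\Gamma_2^p=\Gamma_3$ and $\Gamma_2^{p^2}=\Gamma_4\geq\Gamma_2'$. So $\Gamma_2$ is powerful, of rank at most $r^2$. It is normal of index at most $p^{2r^2}$ in $\Aut(A)$, and therefore $S/C_S(A)$ has rank at most $3r^2$. $\Box$

\begin{prop}
In a finite $p$-group $P$ of rank at most $R$, where $R\geq2$, the solutions of $x^p=1$ form at most $p^{O(R\log R)}$ conjugacy classes.
\end{prop}
\pf Take $U$ as in (P2) and put $U_j=U^{p^j}$. By (P3), the set $\Omega=\{x\in U_1:x^{p^2}=1\}$ is a normal subgroup of $P$ of order at most $p^{2R}$. Its derived length is $O(\log R)$, so it has a characteristic series with $O(\log R)$ elementary abelian factors. Every $p^{\lceil\log R\rceil}$th power in $P$ centralises these factors. Moreover, if an automorphism of a group is trivial on an elementary abelian normal subgroup and on the quotient, then its $p$th power is trivial. It follows that $U_c$ centralises $\Omega$ for some $c$ with $2\leq c=O(\log R)$.

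Let $E=\{x\in U_c:x^p=1\}$. For $j\geq c$ we have
\begin{equation}
x\in U_c\ \text{ and }\ x^p\in U_{j+1}\quad\Longrightarrow\quad x\in EU_j .
\end{equation}
This follows by reverse induction on $j$, much as in \cite[Lemma 2.1]{tw}. It is clear if $U_{j+1}=\{1\}$. In general write $x^p=t^p$ with $t\in U_j$. As $[x,t]\in U_{j+2}$ we get $(xt^{-1})^p\in U_{j+2}$, and so $xt^{-1}\in EU_{j+1}$.

Now fix $a\in P$ with $a^p=1$ and let
$$T=\{y\in\Omega\cap U_c:[y,a]\in E\}.$$
This is a central subgroup of $U_c$ containing $E$, and $T/E$ is central of exponent dividing $p$ in $\langle a\rangle U_c/E$. We claim that, for $j\geq c+1$, every $b\in aU_j$ with $b^p\in E$ is conjugate under $U_c$ to an element of $aT$. Again we use reverse induction, the case $U_j=\{1\}$ being clear.

Write $b=av$ with $v\in U_j$, and put
$$z=b^p=v^{a^{p-1}}\cdots v^av\in E\cap U_j .$$
Then $z$ commutes with $b$ and with $v$, and hence with $a$. Choose $y,w\in U_{j-1}$ with $y^p=z$ and $w^p=v$. The element $y$ lies in the abelian group $\Omega\cap U_c$, and $[y,a]^p=[z,a]=1$. Thus $y\in T$.

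As $j\geq3$, the group $M=U_{j-1}/U_{j+2}$ is abelian. We write it additively, as a module for $\langle a\rangle$. Let $h\in\mathbb Z[X]$ be defined by $1+X+\cdots+X^{p-1}=p+(X-1)h(X)$. In $M$ the formula for $z$ becomes
$$py=p\bigl(v+(a-1)h(a)w\bigr).$$
Choose $g\in U_{j-1}$ representing $-h(a)w$. Then $b^g=av_1$, where $v_1=(g^a)^{-1}vg$ represents $v+(a-1)h(a)w$. Hence $(v_1y^{-1})^p\in U_{j+2}$, and (1) gives $v_1y^{-1}\in EU_{j+1}$. We can therefore write $b^g=b_1y_1$ with $b_1\in aU_{j+1}$ and $y_1\in T$. Since $y_1$ is central of order dividing $p$ modulo $E$, we still have $b_1^p\in E$. By induction $b_1$ is conjugate under $U_c$ into $aT$. As $U_c$ centralises $y_1$, the same holds for $b$. This proves the claim.

Thus the solutions of $x^p=1$ in any one coset of $U_{c+1}$ lie in at most $p^{2R}$ conjugacy classes. The number of cosets is $p^{O(R\log R)}$. $\Box$

\begin{theo}
Let $H$ be a $p$-group of rank at most $r$. Up to isomorphism, at most $p^{O(r^2\log r)}$ groups contain $H$ as a subgroup of index $p$.
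\end{theo}
\pf Such a group is an extension of $H$ with quotient $C_p$, and gives an element of $\Out(H)$ of order dividing $p$. Conjugate elements give the same isomorphism classes of groups, so we may take the element in a fixed Sylow $p$-subgroup. By Lemma 3.1 and Proposition 3.2 there are $p^{O(r^2\log r)}$ cases. In each of them there are at most $|H^2(C_p,Z(H))|\leq p^r$ extensions. $\Box$

\section{Growth of $p$-groups of given rank}

We next count the groups of small Sims rank. Such a group has a normal subgroup with few generators and with abelian quotient.

\begin{lemm}
For $s\geq1$ there are at most $p^{O(nsr\log r)}$ $s$-generator $p$-groups of order at most $p^n$ and rank at most $r$.
\end{lemm}
\pf Each non-trivial group of this kind is a central extension, with kernel $C_p$, of a smaller one. It thus suffices to show that $\dim H^2(H,\F_p)=O(sr\log r)$ for every such group $H=\langle h_1,\ldots,h_s\rangle$. We do this by finding a pro-$p$ presentation with that many relations.

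Take $U\leq H$ as in (P2), of index $p^k$. Choose $g_1,\ldots,g_m$ representing generators of the successive factors of a descending chief series of $H/U^{p^2}$ through $U/U^{p^2}$. Then $m\leq k+2r=O(r\log r)$ and $U=\langle g_{k+1},\ldots,g_m\rangle$. Regard the $g_i$ as fixed words in the $h_l$. In $H$ there are relations expressing each $h_l$ as a word in the $g_i$, and expressing each of $[g_i,h_l]$ and $g_i^p$ in the form
$$(\text{a word in }g_{i+1},\ldots,g_m)\cdot(\text{a word in }g_{k+1},\ldots,g_m)^{p^2}.$$
Let $\tilde H$ be the pro-$p$ group on $h_1,\ldots,h_s$ defined by these $s+(s+1)m$ relations, and let $\tilde U$ be its closed subgroup generated by $g_{k+1},\ldots,g_m$. The relations show that $\tilde U$ is normal and that $|\tilde H/\tilde U^{p^2}|\leq p^m$. So the natural map $\tilde H/\tilde U^{p^2}\to H/U^{p^2}$ is an isomorphism. In particular $\tilde U/\tilde U^{p^2}\cong U/U^{p^2}$, and $\tilde U$ is powerful with at most $r$ generators. The kernel of $\tilde H\to H$ lies in $\tilde U$, so by (P1) at most $r$ further relations are needed. $\Box$

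\medskip
For a finite abelian $p$-group $B$, written additively, we call the numbers $\ell(p^{t-1}B/p^tB)$, $t\geq1$, the {\it layers} of $B$. We write $B[p^e]$ for the kernel of multiplication by $p^e$.

\begin{lemm}
Let $X$ and $B$ be finite abelian $p$-groups with layers $x_t$ and $b_t$. For any action of $X$ on $B$ we have
$$\ell(H^2(X,B))\leq\sum_t\binom{x_t+1}{2}b_t .$$
\end{lemm}
\pf Let the cyclic factors of $X$ have orders $p^{e_1}\geq\cdots\geq p^{e_d}$, and write $X=X_1\times C$ where $C$ is the last factor. The Lyndon--Hochschild--Serre spectral sequence gives
$$|H^2(X,B)|\leq|H^2(X_1,B^C)|\cdot|H^1(X_1,H^1(C,B))|\cdot|H^2(C,B)|.$$
Both $H^1(C,B)$ and $H^2(C,B)$ are sections of $B$ killed by $p^{e_d}$, so they have order at most $|B[p^{e_d}]|$. As $X_1$ has $d-1$ generators, the last two factors together are at most $|B[p^{e_d}]|^d$. By induction,
$$\ell(H^2(X,B))\leq\sum_jj\,\ell(B[p^{e_j}])=\sum_jj\sum_{t\leq e_j}b_t=\sum_t\binom{x_t+1}{2}b_t.\quad\Box$$

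\begin{prop}
We have $f_r(p^n)\leq p^{r^3\psi(n/r)+O(nr^{5/3}\log r)}$.
\end{prop}
\pf Let $s=O(r^{2/3})$ be the bound in Theorem 2.3. We first count the $p$-groups $G_0$ of order at most $p^n$, rank at most $r$ and Sims rank at most $s$. Choose an $s$-generator subgroup $H$ with $H'=G_0'$. Then $H$ is normal and $X=G_0/H$ is abelian.

There are $p^{O(nsr\log r)}$ choices for $H$ by Lemma 4.1, and $p^{O(n)}$ for $X$. As $|\Aut(H)|\leq p^{ns}$, there are at most $p^{nsr}$ homomorphisms $X\to\Out(H)$. These choices leave at most $|H^2(X,Z(H))|$ possibilities for $G_0$. The layers of $X$ and $Z(H)$ are at most $r$, and together they sum to at most $n$. By Lemmas 4.2 and 1.1,
$$\ell(H^2(X,Z(H)))\leq r^3\psi(n/r)+nr .$$
So the number of groups $G_0$ satisfies the stated bound.

By Theorem 2.3, any group of order $p^n$ and rank at most $r$ is reached from such a $G_0$ by at most $n/r^{1/3}$ extensions of index $p$, through groups of rank at most $r$. By Theorem 3.3 this contributes a factor $p^{O(nr^{5/3}\log r)}$. $\Box$

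\head{A family of groups of class two} For the lower bound we adapt Higman's construction \cite{hi}. Let $1\leq q\leq r$ and write $n=2qm+k$ with $0\leq k<2q$. Put $x=\min(q,\lceil2k/3\rceil)$ and $b=k-x$, so that $0\leq b\leq x$. For $1\leq i\leq q$ let
$$e_i=\begin{cases}m+1&\text{if }i\leq x,\\ m&\text{otherwise,}\end{cases}\qquad
c_i=\begin{cases}m+1&\text{if }i\leq b,\\ m&\text{otherwise.}\end{cases}$$
We discard any index with $e_i=0$. Let $X$ and $B$ be abelian groups with bases $\bar a_i$ and $z_i$ of orders $p^{e_i}$ and $p^{c_i}$ respectively.

For every alternating bilinear map $\beta:X\times X\to B$ there is a central extension $1\to B\to G_\beta\to X\to1$, of order $p^n$, generated by elements $a_i$ with
$$a_i^{p^{e_i}}=z_i,\qquad[a_i,a_j]=\beta(\bar a_i,\bar a_j).$$
To construct it, take a cocycle for the abelian extension with these power relations. Then add the bilinear cocycle whose value at $(\bar a_i,\bar a_j)$ is $\beta(\bar a_i,\bar a_j)$ for $i<j$ and zero for $i\geq j$.

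The number of maps $\beta$ is $p^h$, where
\begin{equation}
h=mq\binom q2+b\binom x2=q^3\psi(n/q)+O(nq).
\end{equation}
The group together with its generators $a_i$ determines $\beta$. Hence each isomorphism class occurs for at most $p^{nq}$ maps.

\begin{prop}
We have $f_r(p^n)\geq p^{r^3\psi(n/r)-O(nr^{3/2})}$. For odd $p$ this bound is attained by powerful groups. For every $p$ and $n\geq4r$ it is attained by powerfully nilpotent groups.
\end{prop}
\pf First take $q=r$ and let $G=G_\beta$. We have $G'\leq B\leq G^p$, so for odd $p$ the group $G$ is powerful. If $n\geq4r$ then $m\geq2$ and $G'\leq G^{p^2}$, so $G$ is powerfully nilpotent for every $p$. In both cases $G$ has rank at most $r$ by (P1), and (2) gives the bound.

It remains to prove the first statement for $p=2$. Let $\kappa=O(\sqrt r)$ be the least positive integer with $\binom\kappa2>2r$, and put $q=r-\kappa$. We may assume $q\geq1$, as the statement is trivial for bounded $r$. Write $B=B_1\times B_2$, where $B_1$ is generated by the $z_i$ with $e_i=1$ and $B_2$ by the others. Then $B_1$ is elementary abelian and $B_2\leq G^4$.

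For a uniformly random $\beta$, the $B_1$-component is a uniformly random alternating map on $V=X/2X$. Call $\beta$ {\it good} if, on every subspace of $V$ of dimension $\kappa$, the values of this component span a subspace of codimension less than $\kappa$ in $B_1$. Summing over $\kappa$ independent vectors of $V$ and $\kappa$ independent functionals on $B_1$, we see that this fails with probability at most $2^{2q\kappa-\kappa\binom\kappa2}\leq1/2$.

Let $\beta$ be good and let $H\leq G$. We show that $d(H)\leq r$. The kernel $K$ of $G\to V$ is generated by the $a_i^2$. It is powerful, since $[a_i^2,a_j^2]=[a_i,a_j]^4$ and $B\leq K$. If the image of $H$ in $V$ has dimension less than $\kappa$, then $d(H)\leq d(H\cap K)+\kappa\leq r$. Otherwise $B=H'JB_2$ for some $J\leq B_1$ of rank less than $\kappa$. Then $G/H'J$ is powerful, so $G/H'$ has rank at most $q+\kappa$, and $d(H)=d(H/H')\leq r$.

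Thus at least half of the groups $G_\beta$ have rank at most $r$. Finally,
$$q^3\psi(n/q)\geq q^3\psi(n/r)\geq r^3\psi(n/r)-\tfrac34\kappa nr .\quad\Box$$

Combining the two propositions we get our main result for $p$-groups.

\begin{theo}
The number of groups of order $p^n$ and rank at most $r$ is
$$p^{r^3\psi(n/r)+O(nr^{5/3}\log r)}.$$
The same estimate holds for the powerful groups among them if $p$ is odd, and for the powerfully nilpotent groups among them if $n\geq4r$.
\end{theo}

\head{Remark} Suppose that $r$ and $n/r$ tend to infinity. There are then $p^{(1/2+o(1))nr^2}$ powerfully nilpotent presentations, in the sense of \cite{tw}, on $r$ generators whose prescribed orders have product $p^n$. A group of order $p^n$ has at most $p^{nr}$ of these. By Theorem 4.5 the number of consistent presentations is thus $p^{(1/4+o(1))nr^2}$, roughly the square root of the total.

\section{Growth of finite groups of given rank}

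Pyber \cite{py} bounded the number of groups with prescribed Sylow subgroups in terms of the largest exponent in the factorisation of the order. We follow his method to get a bound in terms of the rank. We use the following results.
\begin{itemize}
\item[(F1)] Every finite group is generated by two conjugate soluble subgroups \cite{ag}.
\item[(F2)] The group $\GL_d(p)$ has at most $p^{O(d^2)}$ maximal soluble subgroups (\cite{py}, see also \cite[Chapter 14]{bnv}).
\item[(F3)] A completely reducible soluble subgroup of $\GL_d(p)$ has order at most $p^{3d}$ \cite{pa,wo}.
\item[(F4)] Non-abelian finite simple groups have even order and are $2$-generated, and there are at most two of any given order.
\end{itemize}

\begin{prop}
For each prime $p$ dividing $N$ let $P_p$ be a $p$-group. There are at most $N^{O(r\log r)}$ groups of order $N$ and rank at most $r$ whose Sylow subgroups are isomorphic to the $P_p$.
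\end{prop}
\pf Let $G$ be such a group. Let $F=\prod_pO_p$ be its Fitting subgroup and let $G_1$ be the image of $G$ in $\Aut(F)=\prod_p\Aut(O_p)$. We first show that there are $N^{O(r)}$ possibilities for $F$ and $G_1$.

By (F1) we have $G=\langle S,g\rangle$ with $S$ soluble. Let $(Q_p)$ be a Sylow basis of $S$, that is, a family of pairwise permutable Sylow subgroups. Identify $P_p$ with a Sylow subgroup of $G$ containing $Q_p$. There are at most $|P_p|^{2r}$ choices for the subgroups $O_p$ and $Q_p$ of $P_p$, and this choice determines the action of $Q_p$ on $O_p$.

The images in $\Aut(O_p)$ of the $Q_q$ with $q\neq p$ form a Sylow basis of a soluble $p'$-group $L$. Put $d=d(O_p)$. The kernel $K$ of $\Aut(O_p)\to\GL_d(p)$ is a $p$-group of order at most $|O_p|^r$, so $L$ embeds in $\GL_d(p)$. Its image lies in a Hall $p'$-subgroup of a maximal soluble subgroup. By (F2) there are $p^{O(d^2)}$ such Hall subgroups, and by Maschke's theorem and (F3) each has order at most $p^{3d}$. As $L$ is $r$-generated, there are $p^{O(dr)}$ choices for its image. By the Schur--Zassenhaus theorem there are then at most $|K|$ choices for $L$. Next there are at most $|L|$ Sylow bases of $L$, as these are all conjugate. There are then at most $|L|^r$ choices in total for the homomorphisms from the $Q_q$ onto the members of the basis. Since $p^d\leq|O_p|$, all of this amounts to $|O_p|^{O(r)}$ choices.

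These data, for all $p$, determine the image of $S$ in $\Aut(F)$. There are at most $|\Aut(F)|\leq N^r$ choices for the image of $g$, and this gives the bound for $F$ and $G_1$.

Now let $E$ be the product of the components of $G$. Then $\bar E=E/Z(E)$ is a direct product of $t$ non-abelian simple groups, where $t\leq\min(r,\log N)$ by (F4). An integer $M$ has at most $M^2$ ordered factorisations, so (F4) leaves $N^{O(1)}$ choices for $\bar E$. It also gives $|\Aut(\bar E)|\leq|\bar E|^2t!\leq N^{O(\log r)}$. The centraliser in $G$ of the generalised Fitting subgroup $FE$ is $Z=Z(F)$, and an automorphism of $E$ that is trivial on $\bar E$ is trivial. So $\bar G=G/Z$ is an $r$-generated subgroup of $G_1\times\Aut(\bar E)$. There are thus $N^{O(r\log r)}$ possibilities for $\bar G$, together with its action on $Z$.

Finally $G$ is determined by a class in $H^2(\bar G,Z)=\bigoplus_pH^2(\bar G,Z_p)$, where $Z_p=Z(O_p)$. The $p$-component is determined by its restriction to a fixed Sylow $p$-subgroup $\bar P$ of $\bar G$. This restriction is the class of an extension $1\to Z_p\to P_p\to\bar P\to1$, and there are at most $|P_p|^{2r}$ choices for the two maps. This contributes a last factor $N^{2r}$. $\Box$

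\begin{theo}
For every $N=\prod_pp^{n_p}$ and every $r\geq2$,
$$f_r(N)=N^{O(r^{5/3}\log r)}\prod_pp^{r^3\psi(n_p/r)}.$$
\end{theo}
\pf The rank of a nilpotent group is the largest rank of a Sylow subgroup. Together with Proposition 5.1 this gives
$$\prod_pf_r(p^{n_p})\leq f_r(N)\leq N^{O(r\log r)}\prod_pf_r(p^{n_p}).$$
Now apply Theorem 4.5. $\Box$

\begin{coro}
For all $N$ we have $f_r(N)\leq N^{r^2/4+O(r^{5/3}\log r)}$. If $\log x\geq r^{4/3}$, then the number of groups of order at most $x$ and rank at most $r$ is
$$x^{r^2/4+O(r^{5/3}\log r)}.$$
\end{coro}
\pf The upper bounds follow from $\psi(t)\leq t/4$. For the lower bound take $N=2^{\lfloor\log x\rfloor}$ and use $\psi(t)\geq t/4-1/2$ together with $r^3\leq r^{5/3}\log x$. $\Box$

\section{Growth of PN groups of arbitrary exponent}

Let $p$ be odd and put $\alpha=\frac{9+4\sqrt2}{294}$. The count in \cite[Section 5]{tw} gives $p^{\alpha n^3+O(n^2)}$ powerfully nilpotent groups of order $p^n$ and exponent $p^2$. (The denominator is $294$ in the calculation there, and is misprinted as $394$ in the statement.) We now show that allowing all exponents does not increase the growth. Differentiation shows that
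\begin{equation}
(R^3-u^3)/6\leq\alpha(2R-u)^3\qquad\text{for }0\leq u\leq R,
\end{equation}
with equality when $R=\sqrt2\,u$.

Let $G$ be powerfully nilpotent of order $p^n$. By \cite[Theorem 2.7]{tw} it has generators $a_1,\ldots,a_d$, of orders $p^{e_k}$ with $\sum e_k=n$, such that the subgroups $H_i=\langle a_{i+1},\ldots,a_d\rangle G^p$ satisfy $[H_{i-1},G]\leq H_i^p$. Every element has a unique expression $a_1^{l_1}\cdots a_d^{l_d}$ with $0\leq l_k<p^{e_k}$. Moreover $G$ is determined by the $e_k$ and the expressions for the commutators $[a_i,a_j]$ with $j<i$.

Fix the sequence $(e_k)$, for which there are at most $2^n$ choices. Let $j<i$ and put $e=\min(e_i,e_j)$. By (P3), $[a_i,a_j]$ is an element of order at most $p^e$ in $K=H_i^p$. As $H_i$ is powerful, (P1) shows that $K$ is powerful and that $K=\langle b_1\rangle\cdots\langle b_d\rangle$, where $b_k=a_k^{p^2}$ for $k\leq i$ and $b_k=a_k^p$ for $k>i$. Likewise $K^{p^e}=\langle b_1^{p^e}\rangle\cdots\langle b_d^{p^e}\rangle$. Thus exactly $|K:K^{p^e}|$ elements $b_1^{l_1}\cdots b_d^{l_d}$ have all their factors of order at most $p^e$. By (P3) these are all the elements of order at most $p^e$ in $K$. The expression for $[a_i,a_j]$ therefore belongs to a list, not depending on $G$, of length $\prod_k\min(p^e,o(b_k))$.

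Let $r_t$ be the number of $k$ with $e_k\geq t$, and let $m_k$ be the number of $i<k$ with $e_i\geq e_k-1$. Multiplying over all pairs, we find that there are at most $p^h$ groups for our sequence, where
$$h=\sum_{t\geq1}\binom{r_t}2r_{t+2}+\sum_{k:\,e_k\geq2}\binom{m_k}2 .$$

The first sum does not depend on the order of the $e_k$. The second does not decrease if we move the terms equal to $1$ to the front. Nor does it decrease if we interchange adjacent terms with $2\leq e_k<e_{k+1}$, since the summand of the smaller term gains $m_k$ while that of the larger loses at most $m_k$. To bound $h$ we may thus assume that the terms equal to $1$ come first and that the rest are non-increasing. With $u=r_1-r_2+r_3$, the second sum is then
$$\binom{r_3}3+\sum_{k=u+1}^{r_1}\binom{k-1}2\leq\frac{r_3^3+r_1^3-u^3}6 .$$
Put $v=r_1+r_2+r_3=2(r_1+r_3)-u$, and notice that $r_2\leq v/2$. Using (3) and the inequality $3\alpha>1/8$, we get
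$$h\leq\frac{(r_1+r_3)^3-u^3}6+\frac{r_2^2(n-v)}2\leq\alpha v^3+\frac{v^2(n-v)}8\leq\alpha n^3 .$$
There are therefore at most $2^np^{\alpha n^3}$ groups, and we have proved the following.

\begin{theo}
For odd $p$, the number of powerfully nilpotent groups of order $p^n$ is $p^{\alpha n^3+O(n^2)}$, where $\alpha=\frac{9+4\sqrt2}{294}$.
\end{theo}

\head{Remark} As $\alpha<2/27$, powerfully nilpotent groups grow more slowly than all $p$-groups when the rank is unrestricted. By Theorem 4.5 the difference in the leading term disappears for rank at most $r$ once $n\geq4r$. For an individual small value of $r$, our estimates do not give the exact exponential rate of growth in $n$.

\end{document}
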